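# Finiteness of the rational isolated $j$-invariants, without Serre's uniformity conjecture

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A closed point on a curve over $\mathbb Q$ is *isolated* if it does not move in a family of effective divisors parametrised by $\mathbb P^1$ or by an abelian variety of positive rank. Sporadic points are isolated. An *isolated $j$-invariant* is the $j$-invariant of an isolated point on some $X_1(N)$.

Clark, Cook and Stankewicz [CCS] read off the degrees of CM points from the orbits of Cartan subgroups, and so produced sporadic points. Bourdon, Ejder, Liu, Odumodu and Viray [BELOV] asked whether there are only finitely many isolated $j$-invariants of each degree. In degree one, the best previous results are these.

* The answer is yes **if** Serre's uniformity conjecture holds [BELOV].
* Unconditionally, finiteness is known for prime-power levels [E] and for levels $p^aq^b$ [B]. The general case is left open in [B].
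* For non-CM $E/F$ with $j(E)\in\mathbb Q$, the exponent of $E(F)_{\rm tors}$ is $O_\epsilon([F:\mathbb Q]^{1/2+\epsilon})$ [B], improving [CP] and [BG].

We settle the question in degree one and remove the $\epsilon$.

**Theorem 1.** *There is an integer $M^*$ with the following property. For every non-CM $j\in\mathbb Q$ and every $N$, each closed point of $X_1(\gcd(N,M^*))$ above $j$ has exactly one preimage in $X_1(N)$. Consequently there are only finitely many isolated $j$-invariants in $\mathbb Q$. Both statements also hold for the curves $X_0(N)$.*

**Corollary 2.** *There is an absolute constant $C$ such that every non-CM elliptic curve $E$ over a number field $F$ with $j(E)\in\mathbb Q$ satisfies*
$$\exp E(F)_{\rm tors}\le C[F:\mathbb Q]^{1/2},\qquad \#E(F)_{\rm tors}\le C^2[F:\mathbb Q].$$

The first bound is optimal up to the constant. The constants $M^*$ and $C$ are ineffective, but the result behind them is explicit. Put $p_1=2^{2^{29}}$.

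**Theorem 3.** *Let $E/\mathbb Q$ be a non-CM elliptic curve. Suppose that either*

(a) *its mod $p$ representation is not surjective for some prime $p>p_1$, or*

(b) *$j(E)\in\mathbb Z$ and $\log|j(E)|>10^{400}$.*

*Then for every $N$, the curve $X_1(N)$ has exactly one closed point above $j(E)$.*

**A recent announcement.** Turcas [T] deduces Serre's conjecture from the Bombieri–Lang conjecture. He also reports an announcement by Alpöge of 7 December 2026, with proofs omitted, of Bombieri–Lang and of surjectivity over $\mathbb Q$ for $p>2^{2^{161}}$. Once established, either claim would give Theorem 1 and Corollary 2 through [BELOV]. We use neither, and we do not prove Serre's conjecture. Theorem 3(a) also covers primes below the announced bound.

**Method.** We start from the observation of [CCS, §2.4 and Remark 8.1]. A non-split Cartan subgroup is transitive on the points of order $p$, and in the CM case twisting saves a bounded factor only once, not once per prime. For a non-CM curve, inertia supplies such Cartan subgroups up to index at most $4$. The difficulty is to exclude a saving at each prime.

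We show that any second Galois orbit leads to a contradiction. For integral $j$ we use Runge's method, following [BP] and [LL]. For non-integral $j$ we use Mazur's method [Ma] with Merel's winding quotient [Me]. This was done for particular level structures in [DM], [Le] and [LL], and Bourdon [B] suggested trying it on entanglement curves. Our main new ingredients work at arbitrary level. They are a non-vanishing theorem for prescribed representations of $\mathrm{GL}_2(\mathbb Z/N)$ (Proposition 7), and a construction of suitable representations modulo a prime of bad reduction (Proposition 10).

## 2. Galois orbits

Write $e(x)=e^{2\pi ix}$, and let $\nu(n)$ be the number of prime factors of $n$. Let $V_N$ be the set of row vectors of order $N$ in $(\mathbb Z/N)^2$.

Fix a non-CM curve $E/\mathbb Q$ with invariant $j$. Let $G\subset \mathrm{GL}_2(\widehat{\mathbb Z})$ be generated by $-1$ and the image of Galois, acting on the right. Quadratic twisting does not change $G$. The closed points of $X_1(N)$ above $j$ are the $G$-orbits on $V_N$.

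Let $\mathcal S$ be the set of primes $p\ge11$ for which $G \bmod p$ lies in the normaliser $C_p^+$ of a non-split Cartan subgroup $C_p$. We use the following known results.

**(Q1)** If $p\geq 11$, $p\notin\mathcal S$ and the mod $p$ representation is not surjective, then $p\le37$ [Ma, Se, BPR] and $G$ is intransitive on $V_p$. Indeed, Borel subgroups and split Cartan normalisers are intransitive. Exceptional images occur only for $p=13$ [Se, Li], where their order is prime to $7$.

**(Q2)** If $p\ge11$ and the mod $p$ representation is surjective, then $G$ contains $\mathrm{SL}_2(\mathbb Z_p)$, placed in the $p$-component [BELOV, §3.2].

**(Q3)** [LF, Theorem 5.2] Let $n$ be a product of $\nu$ distinct primes of $\mathcal S$, and let $h_F$ be the stable Faltings height. Then
$$n/2^{\nu}\le 10^{7/2}\big(\max(h_F(E),985)+4\nu\log2\big).$$

**(Q4)** (Weil [W]) Let $p$ be odd, $\theta\in\mathbb F_{p^2}\setminus\mathbb F_p$, and $\eta$ a character of $\mathbb F_{p^2}^\times$. For $\eta\ne1$ and any $c$,
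$$\Big|\sum_{x\in\mathbb F_p}\eta(x-\theta)e(cx/p)\Big|\le2\sqrt p.$$
For any $\eta$ and any squarefree quadratic $R\in\mathbb F_p[x]$ with $R(\theta)\ne0$,
$$\Big|\sum_{x\in\mathbb F_p}\eta(x-\theta)\Big(\frac{R(x)}p\Big)\Big|\le3\sqrt p.$$

The next lemma is a standard local computation in the style of [Se].

**Lemma 4.** *Let $p\in\mathcal S$.*

(a) *If $v_\ell(j)<0$, then $p\mid v_\ell(j)$ and $\ell\equiv\pm1\pmod p$. In particular $\ell\ge2p-1$.*

(b) *$G$ has a subgroup $I_p$, trivial in all components other than $p$, whose reduction is a subgroup of $C_p$ of index at most $4$ containing the scalars. Its orbits on primitive vectors of $\mathbb Z_p^2$ are the full preimages of its orbits on $V_p$.*

*Proof.* The group $C_p^+$ has order prime to $p$. Its elements outside $C_p$ have trace $0$, and hence order dividing $2(p-1)$. If an element of $C_p^+$ has eigenvalues in $\mathbb F_p$, their ratio is $\pm1$.

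(a) Over $\mathbb Q_\ell$, the curve is a quadratic twist of a Tate curve. The ratio of the diagonal characters on $E[p]$ is the cyclotomic character, so $\ell\ne p$ and $\ell\equiv\pm1 \pmod p$. As there is no element of order $p$, we have $p\mid v_\ell(j)$.

(b) By (a), $E$ has potentially good reduction at $p$. After a quadratic twist, it has good reduction over an extension of $\mathbb Q_p^{\rm ur}$ of degree $e_p\in\{1,3,4\}$. Let $I_p$ be the image of the Galois group of this extension. It acts trivially on prime-to-$p$ torsion.

Ordinary reduction would give an eigenvalue ratio of order at least $(p-1)/4>2$. So the reduction is supersingular. It has an automorphism of order $e_p$, so $e_p\mid p+1$.

Consider valuations in the formal group, with $v(p)=1$. Suppose the nonzero points of $E[p]$ had unequal valuations. Then $p^2-p$ of them would have valuation $\beta/(p^2-p)$, with $\beta\in(0,1)\cap e_p^{-1}\mathbb Z$. This forces an orbit of size divisible by $p$, which is impossible. So all have valuation $1/(p^2-1)$. By the Newton polygon of $[p]$, points of order $p^k$ then have valuation $1/(p^{2k-2}(p^2-1))$.

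Thus $I_p\bmod p$ is tame, hence cyclic, of order divisible by $(p^2-1)/e_p>2(p-1)$. It therefore lies in $C_p$ and contains the $e_p$-th powers, which include the scalars. Orbits on $V_{p^k}$ have size divisible by $p^{2k-2}$, while orbits on $V_p$ have size prime to $p$. This gives the last claim. ∎

We call the $I_p$-orbits on $V_p$, or on $\mathbb P^1(\mathbb F_p)$, *classes*. Let $(1,\theta)$ be an eigenvector of $C_p$ over $\mathbb F_{p^2}$. The map $(a,b)\mapsto b-a\theta$ identifies the classes with the cosets of a subgroup of $\mathbb F_{p^2}^\times$ that contains $\mathbb F_p^\times$ and has index at most $4$.

Call $d$ a *minimal level* if $G$ is intransitive on $V_d$ but transitive on $V_{d'}$ for every proper divisor $d'$ of $d$. Call a function on $V_d$ *new* if it sums to zero on each fibre of $V_d\to V_{d/r}$, for each prime $r\mid d$. At a minimal level, every $G$-invariant function of mean zero is new.

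**Lemma 5.** *A minimal level has the form $d=Mn$, where $n$ is a product of distinct primes of $\mathcal S$, no prime of $\mathcal S$ divides $M$, and $M$ either divides $420^3$ or is a prime at most $37$.*

*Proof.* By (Q2) and Lemma 4(b), no surjective prime $p\ge11$ divides $d$, and $p^2\nmid d$ for $p\in\mathcal S$. If any other prime $p\ge11$ divides $d$, then $d=p\le37$ by (Q1).

Now write $d=r^kd'$ with $r$ prime and $r\nmid d'$. Put $s=2$ if $r=2$, and $s=1$ otherwise. It remains to show $k\le3s$, and we may assume $k>s$. Fix a primitive $v\in\widehat{\mathbb Z}^2$. Let $G'$ consist of the $g\in G$ with $g\equiv1\pmod{r^s}$ that fix $v\bmod d'$.

The stabiliser of $v\bmod rd'$ is transitive on its $r^{2k-4}$ lifts to level $d/r$. The group $G'$ is normal in this stabiliser, of index dividing $(r-1)r^{4s-3}$. So the $G'$-orbit of $v\bmod r^{k-1}$ has at least $r^{2k-4s-1}$ elements.

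For $i\ge s$ consider the subspace
$$W_i=\{(vg-v)/r^i \bmod r:\ g\in G',\ vg\equiv v \bmod r^i\}\subset\mathbb F_r^2.$$
Since $1+g+\dots+g^{r-1}\equiv r\pmod{r^2}$ on $G'$, taking $r$-th powers gives $W_i\subset W_{i+1}$. Intransitivity at level $d$ forces $W_{k-1}\neq\mathbb F_r^2$. So the same orbit has $\prod_{i=s}^{k-2}|W_i|\le r^{k-1-s}$ elements. Comparing the two bounds gives $k\le3s$. ∎

## 3. Integral $j$-invariants

**Proposition 6.** *Suppose $j\in\mathbb Z$ and $G$ is intransitive on some $V_N$. Then $\log|j|\le10^{400}$, and every prime of $\mathcal S$ is at most $10^{400}$.*

*Proof.* Take a minimal level $d=Mn$ as in Lemma 5, so that $M\le10^8$, and put $\nu=\nu(n)$. Write $E(\mathbb C)=\mathbb C/(\mathbb Z\tau+\mathbb Z)$ with $\tau$ in the standard fundamental domain. Put $L=2\pi\operatorname{Im}\tau$, and identify $(a,b)\in V_d$ with $(a\tau+b)/d$.

*Step 1: a test function.* Let $G$ act contragrediently on column vectors. An automorphism of a finite abelian group has as many fixed points as its dual. By Burnside's lemma, $d$ is therefore also a minimal level for the action on columns.

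For either action, every orbit of primitive vectors has density at least $1/(4M^2)$. This is clear if $n=1$. If $p\mid n$, an orbit contains at least a quarter of each fibre over level $d/p$, by Lemma 4(b).

Let $y_0=(1,0)^t$. On primitive columns, take the indicator function of the orbit of $y_0$ minus its mean. Decompose it into eigenfunctions for the scalars, which act through $(\mathbb Z/M)^\times$. Some component $h$ is $G$-invariant and new, and satisfies
$$|h|\le1,\qquad |h(y_0)|\ge 1/(4M^3),\qquad h(ky)=\chi(k)h(y)$$
for an even character $\chi$ modulo $d$. Extend $h$ by zero and set
$$f(v)=d^{-1}\sum_yh(y)e(-vy/d).$$

The function $f$ is $G$-invariant. It is supported on $V_d$ because $h$ is new, and it is new because $h$ is supported on primitive vectors. Parseval's identity and the density bound give $|f|\le2M$.

The Fourier series of the Bernoulli polynomial $B_2$ gives, with $0\le a<d$,
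$$\Big|\sum_{a,b}f(a,b)B_2(a/d)\Big|=\frac d{\pi^2}|h(y_0)L(2,\chi)|\ge\frac d{60M^3}.\tag{1}$$
Here we used $|L(2,\chi)|\ge\zeta(4)/\zeta(2)=\pi^2/15$.

Expand $f$ in characters of the classes at the primes dividing $n$. Only nontrivial characters occur, so there are at most $3^\nu$ terms. Apply (Q4) at the primes $p\nmid k$, and evaluate directly at the primes $p\mid k$. For $k,m\ge1$ this gives
$$\Big|\sum_bf(k,b)e(\pm mb/d)\Big|\le 2M^2\,6^\nu\sqrt{n\gcd(m,n)}.\tag{2}$$

*Step 2: local heights.* The archimedean Néron function is [Si2, VI.3.4]
$$\Lambda(a,b)=\frac L2B_2\Big(\frac ad\Big)-\sum_{\substack{k\ge0\\k\equiv a\ (d)}}\log\Big|1-e\Big(\frac{k\tau+b}d\Big)\Big|-\sum_{\substack{k>0\\k\equiv-a\ (d)}}\log\Big|1-e\Big(\frac{k\tau-b}d\Big)\Big|.$$

The local heights of a torsion point sum to zero, and $E$ has potentially good reduction everywhere. So the finite places contribute $0$ unless $d$ is a power of a prime $r$. In that case they contribute between $0$ and $(\log r)/\varphi(d)$, by [Si2, VI.4.1] and [Si1, IV.6.1]. Summing over Galois orbits gives
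$$\Big|\sum f\Lambda\Big|\le 2M\cdot2d\log d.$$

In $\sum f\Lambda$, the terms with $k=0$ contribute at most $2M\,d\log d$ in absolute value. Expand the other logarithms and use (2). They contribute at most
$$4M^26^\nu\sqrt n\sum_{k,m\ge1}m^{-1/2}e^{-Lkm/d}\le12M^26^\nu\sqrt n\,d/L.$$
With (1), we obtain
$$L\le720M^4\log d+1440M^56^\nu\sqrt n/L.$$
The primes dividing $n$ are at least $11$, so $6^{\nu/2}\le n^{3/8}$ and $2^\nu\le n^{3/10}$. Hence $L\le10^{37}n^{5/8}$.

*Step 3: conclusion.* Since $j\in\mathbb Z$, the usual formula for the Faltings height gives $h_F(E)\le L$. By (Q3), $n^{7/10}\le10^{41}n^{5/8}$. So $n\le10^{547}$ and $L\le10^{380}$. Finally $\log|j|\le L+3$, and (Q3) applied to a single prime bounds that prime. ∎

## 4. Rank zero forms of prescribed type

In this section $N=Mn$, where $M\le10^8$ and $n>p_1$ is odd, squarefree and prime to $M$. Put
$$\mathcal G=\mathrm{GL}_2(\mathbb Z/N),\quad \zeta=e(1/N),\quad T=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad w=\begin{pmatrix}0&-1\\1&0\end{pmatrix},$$
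$$A=\{\operatorname{diag}(a,1)\}\subset\mathcal G,\qquad \mathbf e_\psi=\frac1N\sum_{x\bmod N}\zeta^xT^x.$$

Let $X(N)/\mathbb Q$ be the compactified moduli curve of pairs $(E,\phi)$ with $\phi:E[N]\cong(\mathbb Z/N)^2$. It is not geometrically connected. Its non-cuspidal complex points are $\mathrm{SL}_2(\mathbb Z)\backslash(\mathbb H\times\mathcal G)$, where $(\tau,g)$ carries the level structure $(a\tau+b)/N\mapsto(a,b)g$.

Let $\mathcal W=H^0(X(N)_{\mathbb C},\Omega^1)$. An element of $\mathcal W$ is a family $(\omega_g)_{g\in\mathcal G}$ with $\gamma^*\omega_{\gamma g}=\omega_g$ for $\gamma\in\mathrm{SL}_2(\mathbb Z)$, and with expansions
$$\omega_g=\sum_{k\ge1}a_k(\omega,g)\,t^k\,\frac{dt}t,\qquad t=e(\tau/N).$$
The group $\mathcal G$ acts by $(h\omega)_g=\omega_{gh}$.

The space $\mathcal W$ is the direct sum of the level $N$ vectors of the cuspidal automorphic representations $\pi$ of weight $2$. Let $\mathcal W^0$ be the part with $L(\pi,\frac12)\ne0$. We need two standard facts.

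**(F1)** $\mathcal W^0$ is the space of differentials of a quotient $J^0$ of $\operatorname{Pic}^0_{X(N)/\mathbb Q}$, and $J^0(\mathbb Q)$ is finite. Indeed, non-vanishing is preserved by Galois conjugation [Sh]. So $J^0$ is isogenous to a product of the varieties $A_F$ attached to newforms with $L(F,1)\ne0$. These have finite Mordell–Weil groups by Kato [K, Corollary 14.3].

**(F2)** The functional $\mathcal I(\omega)=\sum_{g\in A}\int_0^{i\infty}\omega_g$ vanishes on every $\pi$ with $L(\pi,\frac12)=0$. It is the global Hecke integral, which equals $L(\pi,s)$ times an entire function, evaluated at $s=\frac12$.

Call an irreducible representation $\sigma$ of $\mathcal G$ *useful* if:

1. it is trivial on $-1$ and on the scalars congruent to $1$ modulo $M$;
2. $\sigma(\mathbf e_\psi)\ne0$;
3. some $A$-fixed vector is not fixed by $w$.

**Proposition 7.** *Every useful representation occurs in $\mathcal W^0$.*

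*Proof.* Put $\nu=\nu(n)$. Separating the primes below $2^{20}$ gives $2^\nu\le2^{2^{20}}n^{1/20}\le n^{1/19}$. Write $\sigma=\sigma_M\otimes\bigotimes_{p\mid n}\sigma_p$, with all factors unitary.

*Step 1: a test vector.* We claim that each $\sigma_p^A$ has a basis of unit $w$-eigenvectors whose component in each nontrivial $T$-eigenspace has squared norm in $[\frac1{2p},\frac1{p-1}]$.

The centre acts trivially on $\sigma_p$, so $w$ acts on $\sigma_p^A$ as an involution. The group $A$ permutes the nontrivial $T$-eigenspaces transitively. If $\sigma_p$ has no Borel-fixed vector, the squared norms therefore all equal $1/(p-1)$. Otherwise, by condition 2, $\sigma_p$ is the Steinberg representation on functions of sum zero on $\mathbb P^1(\mathbb F_p)$. In that case normalise $\delta_0-\delta_\infty$ and $\delta_0+\delta_\infty-\frac2{p+1}$. This proves the claim.

By condition 3, there is an $A$-fixed vector $v=v_M\otimes\bigotimes v_p$, with each $v_p$ in such a basis, for which
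$$v'=v-wv=v'_M\otimes\bigotimes v_p$$
is nonzero. Scale so that $\|v'\|=1$. Let $v'_k$ be the component of $v'$ on which $T$ acts by $\zeta^{-k}$. Then
$$\|v'_k\|^2\le\gcd(k,n)/\varphi(n).\tag3$$

Some $T$-eigencomponent of $v'_M$ has squared norm at least $1/M$. By inclusion–exclusion, the corresponding residue class modulo $M$ contains a positive integer $m\le2M4^\nu$ prime to $n$. For this $m$,
$$\|v'_m\|^2\ge(M2^\nu n)^{-1}.\tag4$$
Choose a unit vector $\xi$ in the dual $\sigma^\vee$ with $T\xi=\zeta^m\xi$ and $\xi(v')=\|v'_m\|$.

*Step 2: a cusp form close to $\xi\,e(m\tau/N)\,d\tau$.* Write $\tau=x+iy$. Choose a smooth function $0\le\beta(y)\le1$ with $|\beta'|\le2$, equal to $0$ for $y\le1$ and to $1$ for $y\ge2$. Let $\alpha=a(\tau)\,d\tau$ be the $\sigma^\vee$-valued form that equals $\beta(y)\,\xi\,e(m\tau/N)\,d\tau$ on $y>1$, satisfies $\gamma^*\alpha=\sigma^\vee(\gamma)\alpha$ for $\gamma\in\mathrm{SL}_2(\mathbb Z)$, and vanishes off the translates of $\{y>1\}$.

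The form $\alpha$ is smooth on the compactification of $\Gamma(N)\backslash\mathbb H$. Hodge theory gives $\alpha=P+\partial u$, with $P$ holomorphic and $u$ smooth of hyperbolic mean zero. By uniqueness, $P$ and $u$ are equivariant.

Let $\mathcal F$ be the standard fundamental domain, and put
$$D^2=\int_{\mathcal F}\|u_\tau\|^2\,dx\,dy=\frac14\int_{\mathcal F}\|\nabla u\|^2\,dx\,dy.$$
On $\mathcal F$, the derivative $a_{\bar\tau}$ has norm at most $1$ and is supported in $1\le y\le2$. Use the orthogonality of $P$ and $\partial u$, then Stokes' theorem, and then Selberg's bound $\lambda_1\ge3/16$ for $\Gamma(N)$ [Sel]:
$$D^2=\Big|\int_{\mathcal F}\langle a_{\bar\tau},u\rangle\,dx\,dy\Big|\le2\Big(\int_{\mathcal F}\|u\|^2\frac{dx\,dy}{y^2}\Big)^{1/2}\le\frac{16}{\sqrt3}D.$$
So $D<10$.

The strip $0\le x<1$, $y>\frac12$ meets each $\mathrm{SL}_2(\mathbb Z)$-orbit at most three times. On it, $a-\xi\,e(m\tau/N)$ has norm at most $5$ and vanishes for $y\ge2$. Hence
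$$P-\xi\,e(m\tau/N)\,d\tau=\sum_{k\ge1}r_k\,e(k\tau/N)\,d\tau$$
has $L^2$-norm at most $25$ on the strip. Here $Tr_k=\zeta^kr_k$. Put $c_k=\frac N{2\pi k}e^{-2\pi k/N}$. Parseval's identity gives
$$\sum_kc_k\|r_k\|^2\le1250.\tag5$$

*Step 3: the period.* Split the path at $i$ and apply $w$ to the lower half:
$$\int_0^{i\infty}P(v)=\int_i^{i\infty}P(v')=i\Big(c_m\|v'_m\|+\sum_kc_k\,r_k(v'_k)\Big).$$
Since $m\le N/20$, we have $c_m\ge N/(10m)$. By (4), the first term is at least $\sqrt n/(20\sqrt M\,2^{5\nu/2})$.

By (3), $\sum_kc_k\|v_k'\|^2\le M4^\nu\log N$. By (5) and Cauchy–Schwarz, the second term has absolute value at most $36\cdot2^\nu\sqrt{M\log N}$. As $n>720^2M^22^{7\nu}\log N$, the period is nonzero.

The map $z\mapsto\big(P(\sigma(g)z)\big)_{g}$ is a $\mathcal G$-homomorphism $\sigma\to\mathcal W$. We have shown that $\mathcal I$ does not vanish on the image of $v$. By (F2), the projection of this map to $\mathcal W^0$ is nonzero. ∎

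## 5. Non-integral $j$-invariants

Assume throughout this section that $v_\ell(j)<0$ for some prime $\ell$, that $\mathcal S$ contains a prime $p_*>p_1$, and that there is a minimal level $d$. We derive a contradiction.

Fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. Let $q$ be the Tate parameter of $E$. Choose coordinates so that, at every level $N$, the vector $(a,b)$ is the point $q^{a/N}e(b/N)$. The line $\infty=\langle(0,1)\rangle$ is then $\mu_N$.

Suppose $d$ is prime and the orbits on $\mathbb P^1(\mathbb Z/d)$ are exactly $\{\infty\}$ and its complement. Then replace $E$ by $E/\mu_d$. This preserves our assumptions, and the new curve has the stable line $E[d]/\mu_d\ne\infty$. **So we may exclude this configuration.**

Define $M$ as follows.

* If $d$ has a prime factor outside $\mathcal S$, take $M$ as in Lemma 5.
* Otherwise, if $d$ has a prime factor below $1000$, let $M$ be one such prime.
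* Otherwise put $M=1$.

In all cases $M\le10^8$ and $M^{\varphi(M)}<p_1$. (Note that $420^3<2^{27}$ and $\varphi(420^3)<1.7\cdot10^7$.) Put $n=\operatorname{lcm}(d/M,p_*)$ and $N=Mn$, so that §4 applies. Lemma 4(a) gives
$$\ell>p_1,\qquad \ell\nmid|\mathcal G|,\qquad n\mid v_\ell(q).$$

Let $H$ be the image of $G$ in $\mathcal G$, and let $\mathbf e_H$ be its averaging idempotent. Work over a sufficiently large finite extension of $\mathbb Q_\ell$, with ring of integers $\mathcal O$ and maximal ideal $\lambda$. Representations of $\mathcal G$ modulo $\lambda$ are semisimple, and reduction $\sigma\mapsto\bar\sigma$ is a bijection on irreducibles.

Let $\mathcal W^0_{\mathcal O}$ be the lattice of forms in $\mathcal W^0$ with integral expansions. By the $q$-expansion principle, such a form vanishes modulo $\lambda$ if its expansion does so at one cusp of each geometric component.

**Lemma 8.** *The operator $\mathbf e_\psi\mathbf e_H$ annihilates $\mathcal W^0_{\mathcal O}/\lambda$.*

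*Proof.* The point $x=(E,\phi)$ lies in the residue disc of the cusp $c=(i\infty,1)$, at the parameter value $t_0=q^{1/N}$. Consider the divisor
$$Z=\sum_{h\in H}\big([xh]-[ch]\big).$$
It has degree zero on each component, and its non-cuspidal part is rational. By the Manin–Drinfeld theorem, a multiple of its class is rational. By (F1), its image in $J^0$ is torsion.

The $\ell$-adic logarithm kills torsion, and inside a residue disc it is computed by termwise integration. So for $\omega\in\mathcal W^0_{\mathcal O}$,
$$\sum_{k\ge1}a_k(\mathbf e_H\omega,1)\,t_0^k/k=0.$$
Since $v_\ell(t_0)\ge1/M$ and $\ell>M+1$, we have $v_\ell(t_0^k/k)>v_\ell(t_0)$ for $k\ge2$. Therefore
$$a_1(\mathbf e_H\omega,1)\equiv0\pmod\lambda.\tag6$$

For $k$ prime to $N$, the Hecke operator $T_k$ is given by
$$(T_k\omega)_g=\sum_{aa'=k}\ \sum_b\Big(\tau\mapsto\frac{a\tau+b}{a'}\Big)^*\omega_{\operatorname{diag}(a',a)^{-1}g},$$
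where $b$ runs over multiples of $N$ representing $\mathbb Z/a'$. It commutes with $\mathcal G$ and preserves $\mathcal W^0_{\mathcal O}$. With $g_k=\operatorname{diag}(k,1)^{-1}$, it satisfies $a_1(T_k\omega,1)=a_k(\omega,g_k)$.

We also have $a_k(\omega,T^xg)=\zeta^{-kx}a_k(\omega,g)$ and $g_mT^x=T^{x/m}g_m$. Hence, for $m$ prime to $N$,
$$a_k(\mathbf e_\psi\mathbf e_H\omega,g_m)=\begin{cases}a_1(\mathbf e_HT_k\omega,1)&\text{if }k\equiv m\pmod N,\\0&\text{otherwise.}\end{cases}$$
By (6), all these coefficients vanish modulo $\lambda$. The cusps $(i\infty,g_m)$ meet every component, so the lemma follows. ∎

For a prime $r\mid M$, let $P_r$ be the average over the subgroup of order $r$ in $\langle T\rangle\subset\mathrm{GL}_2(\mathbb Z/M)$. The operator $\Pi=\prod_{r\mid M}(1-P_r)$ projects onto the eigenspaces of $T \bmod M$ whose eigenvalues are primitive $M$-th roots of unity. It acts on functions on $V_d=V_M\times V_{d/M}$ through the first factor.

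**Lemma 9.** *If $M>1$, some $G$-stable subset of $V_d$ has an indicator function $f$ with $\Pi f\ne0$.*

*Proof.* **Case 1: $G$ is transitive on $\mathbb P^1(\mathbb Z/\operatorname{rad}M)$.** Let $f$ be the indicator of an orbit, with mean $\rho$, and suppose $\Pi f=0$. A conjugate of $\Pi$ under $\mathrm{GL}_2(\mathbb Z/M)$ depends only on a line modulo $\operatorname{rad}M$. By transitivity, every conjugate kills $f-\rho$. So $\Pi$ kills a nonzero representation consisting of new functions on $V_M$.

An irreducible constituent of this representation is a tensor product of representations on new functions on the sets $V_{r^k}$, for $r^k\,\|\,M$. On some factor we must have $P_r=1$. The conjugates of $T^{r^{k-1}}$ generate the kernel of $\mathrm{SL}_2(\mathbb Z/r^k)\to\mathrm{SL}_2(\mathbb Z/r^{k-1})$, so this kernel acts trivially on that factor. But the kernel is transitive on each fibre of $V_{r^k}\to V_{r^{k-1}}$, so it fixes no nonzero new function. This is a contradiction.

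**Case 2: $G$ is intransitive on $\mathbb P^1(\mathbb Z/\operatorname{rad}M)$.** By minimality, $d=M$ is squarefree. If $M$ is prime, some orbit of lines is not $T$-stable, because of the configuration we excluded. Its indicator works.

Let $M$ be composite. Let $f$ be the indicator of the orbit of $\infty$ in $\mathbb P^1(\mathbb Z/M)$, with mean $\rho$. Then $f_0=f-\rho$ lies in the tensor product of the Steinberg representations $\mathrm{St}_r$, $r\mid M$. On $\mathrm{St}_r$, which has dimension $r$, the operator $P_r$ is the orthogonal projection onto $\delta_\infty-\frac1{r+1}$.

Put $P_{M'}=\prod_{r\mid M'}P_r$. For a proper divisor $M'$ of $M$, the group $G$ is transitive on $\mathbb P^1(\mathbb Z/M')$. Averaging over the conjugates of $P_{M'}$ and using Schur's lemma gives $\|P_{M'}f_0\|^2=\|f_0\|^2/M'$. A direct computation gives $\|P_Mf_0\|^2=\frac{1-\rho}{\rho M}\|f_0\|^2$. By inclusion–exclusion,
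$$M\,\frac{\|\Pi f_0\|^2}{\|f_0\|^2}=\varphi(M)+\mu(M)\Big(\frac1\rho-2\Big).$$
Let $r$ be the least prime factor of $M$. The orbit surjects onto $\mathbb P^1(\mathbb Z/(M/r))$, so $1<1/\rho\le r+1$. Thus $|1/\rho-2|\le r-1<\varphi(M)$, and $\Pi f=\Pi f_0\ne0$. ∎

**Proposition 10.** *There is a useful representation $\sigma$ with $\bar\sigma(\mathbf e_\psi\mathbf e_H)\ne0$.*

*Proof.* In each case we construct an $H$-invariant, integer-valued function $F$ on a right $\mathcal G$-set with $\mathbf e_\psi F\not\equiv0\pmod\lambda$. Some constituent $\sigma$ of the ambient representation then has $\bar\sigma(\mathbf e_\psi\mathbf e_H)\ne0$. In particular it satisfies condition 2.

**Case $M>1$.** Take $f$ from Lemma 9. By Lemma 4(b), we may view it as a function on $(V_M/\pm1)\times\mathbb P^1(\mathbb Z/n)$. Since $\Pi f\ne0$, there is a point $(v_0,z_0)$ such that
$$\sum_{x\bmod M}\zeta_M^x\,f(v_0T^x,z_0)\ne0\tag7$$
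for one primitive $M$-th root of unity $\zeta_M$. By Galois conjugation, the same holds for every primitive $\zeta_M$. The norm of this sum has absolute value at most $M^{\varphi(M)}<\ell$, so the sum is a $\lambda$-unit.

Let $C^+$ be the image of $\prod_{p\mid n}C_p^+$ in $\mathrm{PGL}_2(\mathbb Z/n)$. On $(V_M/\pm1)\times\mathrm{PGL}_2(\mathbb Z/n)$ define
$$F(v,g)=f(v,z_0g)\,\mathbf 1_{C^+}(g).$$
This function is $H$-invariant. We have $T^x\in C^+$ only when $n\mid x$. So $N(\mathbf e_\psi F)(v_0,1)$ is one of the sums (7), and hence a unit.

The resulting $\sigma=\sigma_M\otimes\bigotimes\sigma_p$ satisfies conditions 1 and 2. By Frobenius reciprocity, $\sigma_M$ has a nonzero vector $v_M$ fixed by the stabiliser of $(0,1)$, which contains $A$ and $T$. Suppose $v_M$ were a $w$-eigenvector. It would then be fixed by $T$ and $wTw^{-1}$, hence by the normal subgroup $\mathrm{SL}_2(\mathbb Z/M)$. That subgroup would act trivially on $\sigma_M$, contradicting condition 2.

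Each $\sigma_p$ has a nonzero $A$-fixed vector $v_p$, obtained by summing a nontrivial $T$-eigenvector over $A$. The vector $v_M\otimes\bigotimes v_p$ verifies condition 3.

**Case $M=1$.** Now every prime factor of $N=n$ exceeds $1000$. Consider ordered pairs $(z,z')$ in $\mathbb P^1(\mathbb Z/n)$ that are distinct modulo every $p\mid n$. The antisymmetric functions on such pairs form the representation of $\mathrm{PGL}_2(\mathbb Z/n)$ induced from the character of $\langle A,w\rangle$ that is $1$ on $A$ and $-1$ on $w$. All its constituents satisfy conditions 1 and 3. It remains to find an antisymmetric $F$.

At each $p\mid n$, choose an affine coordinate on $\mathbb P^1(\mathbb F_p)$ in which $T$ is $z\mapsto z+1$ and the fixed points of $C_p$ are $\pm\sqrt\varepsilon$, with $\varepsilon=\varepsilon_p$ a nonsquare. The function
$$\kappa_p(z,z')=\frac{(z^2-\varepsilon)(z'^2-\varepsilon)}{(z-z')^2}$$
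extends to all pairs of distinct points. It is symmetric and $C_p^+$-invariant. For $\delta\neq0$, expanding shows that $\kappa_p(z+\delta,z-\delta)=\kappa_p(z_0+\delta,z_0-\delta)$ is equivalent to
$$(z^2-z_0^2)(z^2+z_0^2-2\delta^2-2\varepsilon)=0.$$
For $s\in\mathbb F_p^\times$, this has two consequences.

* (i) If $2s^2+2\varepsilon$ is a nonsquare, then $\kappa_p(s+x,-s+x)=\kappa_p(s,-s)$ only for $x=0$.
* (ii) If $s^2+8\varepsilon$ is a nonsquare, then $\kappa_p(s+x,x)=\kappa_p(s,0)$ only for $x=0$ and $x=-s$.

By (Q4) and orthogonality of characters, every class contains at least $(p-21\sqrt p)/8-3>0$ elements $s$ of each kind.

Let $f$ be the indicator of an orbit on $V_d$, viewed as a function on $\mathbb P^1(\mathbb Z/n)$. It is nonconstant and depends only on the tuple of classes. So it takes different values on two tuples that differ at a single prime $r$.

For $p\ne r$, choose $s_p$ of kind (i) in the common class, and put $s_p'=-s_p$. Put $s'_r=0$. Then choose $s_r$ of kind (ii), in whichever of the two classes makes $f(s)\ne f(s')$. Define
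$$F(z,z')=\big(f(z)-f(z')\big)\prod_{p\mid n}\mathbf 1\big[\kappa_p(z,z')=\kappa_p(s,s')\big].$$
This function is antisymmetric and $H$-invariant. By (i) and (ii), at most two terms survive in
$$n(\mathbf e_\psi F)(s,s')=\sum_{x\bmod n}\zeta^xF(s+x,s'+x)=\pm1+b\,\zeta_r.$$
Here $b\in\{0,\pm1\}$ and $\zeta_r$ is a primitive $r$-th root of unity. Since $r$ is odd and $r\ne\ell$, this number is a $\lambda$-unit. ∎

By Proposition 7, this $\sigma$ occurs in $\mathcal W^0$. So $\bar\sigma$ occurs in $\mathcal W^0_{\mathcal O}/\lambda$, contradicting Lemma 8. We have proved the following.

**Proposition 11.** *If $j\notin\mathbb Z$ and $\mathcal S$ contains a prime larger than $p_1$, then $G$ is transitive on every $V_N$.*

## 6. Proofs of the main results

**Proof of Theorem 3.** In case (a), $p\in\mathcal S$ by (Q1). Apply Proposition 6 if $j\in\mathbb Z$, and Proposition 11 otherwise. Case (b) follows from Proposition 6. ∎

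**Proof of Theorem 1.** Let $m$ be the product of the primes up to $p_1$. By [BELOV, Proposition 6.1], there is an integer $M^*$, with the same prime factors as $m$, such that the $m$-adic image of every non-CM $E/\mathbb Q$ is the full preimage of its image modulo $M^*$.

We claim that every $G$-orbit of primitive vectors in $\widehat{\mathbb Z}^2$ is the full preimage of an orbit on $V_{M^*}$. If every $p>p_1$ is surjective, this follows from (Q2) and the choice of $M^*$. Otherwise there is only one orbit, by Theorem 3.

So each orbit on $V_N$ is the full preimage of an orbit on $V_{\gcd(N,M^*)}$, and the same holds for lines. This is the first assertion, for both $X_1$ and $X_0$.

Let $x\in X_1(N)$ be isolated, with $j(x)\in\mathbb Q$ non-CM. The map $\pi:X_1(N)\to X_1(\gcd(N,M^*))$ is unramified above $j(x)$, so $\deg x=\deg\pi\cdot\deg\pi(x)$. Under this equality, the image of an isolated point is isolated [BELOV, Theorem 4.3]. Each of the finitely many curves $X_1(a)$ with $a\mid M^*$ has only finitely many isolated points [BELOV, Theorem 4.2]. There are only thirteen rational CM $j$-invariants, so finiteness follows. The argument for $X_0(N)$ is identical. ∎

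**Proof of Corollary 2.** By Theorem 1, a point of $X_1(N)$ with rational non-CM $j$-invariant has degree at least
$$\frac{|V_N|}{2|V_{M^*}|}\ge\frac{3N^2}{(\pi M^*)^2}.$$
Apply this with $N=\exp E(F)_{\rm tors}$, and use $\#E(F)_{\rm tors}\le N^2$. ∎
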